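\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ts}{\tilde{\sigma}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\title{An $\tilde{O}(n)$ Time Exact Algorithm for RMS Matching in a Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An RMS matching of two sets of $n$ points is a perfect matching that minimizes the sum of
squared edge lengths; its cost determines the $2$-Wasserstein distance. Lahn and Raghvendra
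(SODA 2021) computed an $\eps$-approximate RMS matching in the plane in
$n^{5/4}\poly\{\log n,1/\eps\}$ time and asked for a near-linear bound. Almost-linear time flow
algorithms now give $n^{1+o(1)}\poly(1/\eps)$, but exact algorithms have remained at about
$n^{3/2}$, even for bounded integer coordinates. We compute an \emph{exact} RMS matching of points
in $\{0,\dots,\Delta\}^2$ in $n\,\poly\{\log n,\log\Delta\}$ expected time, and we allow integer
masses on the points. For real coordinates, this gives an $\eps$-approximation in
$n\,\poly\{\log n,\log(1/\eps)\}$ expected time.

Our algorithm approximates the slacks of a dual solution instead of the costs. We show that, for
any feasible dual weights, all $n^2$ slacks are captured within a constant factor by a network of
near-linear size that is nearly planar. One flow computation in this network closes a constant
fraction of the duality gap. The method also gives an exact algorithm with exponent
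$2-2/(\lceil d/2\rceil+1)+\eta$ in $d$ dimensions, and an $\eps$-approximate Euclidean matching in
the plane in $n^{1+\eta}\,\poly\{\log(1/\eps)\}$ time, for every fixed $\eta>0$.
\end{abstract}

\section{Introduction}
Let $A$ and $B$ be multisets of $n$ points in $\R^d$. For $p\ge1$, a perfect matching
$M\subseteq A\times B$ has cost $w_p(M)=\sum_{(a,b)\in M}\|a-b\|^p$. A matching of least cost is
called an \emph{RMS matching} if $p=2$ and a \emph{Euclidean matching} if $p=1$. A matching is
\emph{$\eps$-approximate} if its cost is at most $1+\eps$ times the least cost.

More generally, each point $v$ may carry a positive integer \emph{mass} $\mu(v)$, where $A$ and $B$
both have total mass $U$. A \emph{plan} is a function $f:A\times B\to\R_{\ge0}$ with
$\sum_b f(a,b)=\mu(a)$ and $\sum_a f(a,b)=\mu(b)$, and its cost is
$w_p(f)=\sum f(a,b)\|a-b\|^p$. Some optimal plan is integral, so matching is the case of unit
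masses. For $p=2$, the optimal cost divided by $U$ is the squared $2$-Wasserstein distance, which
is widely used to compare images and other distributions. In this paper, we solve the planar
problem exactly in near-linear time.\footnote{Throughout, $\Ot(\cdot)$ hides factors polynomial in
$\log n$, $\log U$ and $\log\Delta$, where $\Delta$ bounds the coordinates. It never hides a
dependence on $\eps$.}

\paragraph{Previous Results.}
With dynamic weighted nearest neighbor structures~\cite{KMRSS}, the Hungarian algorithm finds an
exact RMS or Euclidean matching in the plane in $\Ot(n^2)$ time. For integer coordinates,
Sharathkumar and Agarwal~\cite{SA12} implemented the scaling method of Gabow and
Tarjan~\cite{GT89} geometrically. With current data structures, their algorithm finds an exact RMS
matching in $\Ot(n^{3/2})$ time, and an $\eps$-approximate Euclidean matching in
$\Ot(n^{3/2}\log(1/\eps))$ time. The same exponent appears in the exact algorithms for Euclidean
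costs of Sharathkumar~\cite{Sha13} and of Park and Oh~\cite{PO26}. It also appears in the exact
algorithm of Jacobs and Phillips~\cite{JP26} for histograms on a $\sqrt n\times\sqrt n$ grid. We
know of no smaller exponent for an algorithm that is exact, or whose dependence on $1/\eps$ is
polylogarithmic.

Faster algorithms exist if a factor $\poly(1/\eps)$ is allowed. For $p=1$, near-linear time is
possible~\cite{RA20}. For $p=2$ in the plane, Phillips and Agarwal~\cite{PA06} obtained
$\Ot(n^{3/2})\poly(1/\eps)$, and Lahn and Raghvendra~\cite{LR21} improved this to
$\Ot(n^{5/4})\poly(1/\eps)$. They asked for near-linear time in the plane and for $o(n^{3/2})$ time
in higher dimensions. Minimum-cost flow has since been solved in almost-linear
time~\cite{CKLPPS,vdB23}. Running these algorithms on a well-separated pair decomposition (WSPD) is
routine and gives an $\eps$-approximation in $n^{1+o(1)}\poly(1/\eps)$ time in any fixed dimension;
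see~\cite{APSZ} for reductions of this kind. We take this as the approximation bound to beat.

\paragraph{Our Results:}
We prove the following theorem.

\begin{theorem}\label{thm:main}
Let $A,B\subset\{0,\dots,\Delta\}^2$ have at most $n$ points each, with positive integer masses of
total $U$ on each side. An integral plan of exactly minimum cost $w_2$ can be computed in
$O(n\,\poly\{\log U,\log\Delta\})$ expected time. In particular, an exact RMS matching can be
computed in $O(n\,\poly\{\log n,\log\Delta\})$ expected time.
\end{theorem}

\begin{cor}\label{cor:real}
For any $A,B\subset\R^2$ with $|A|=|B|=n$ and any $0<\eps\le1/2$, an $\eps$-approximate RMS
matching can be computed in $O(n\,\poly\{\log n,\log(1/\eps)\})$ expected time.
\end{cor}

Both bounds are optimal up to logarithmic factors. The method also applies in higher dimensions
and to Euclidean costs.

\begin{theorem}\label{thm:dim}
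Fix $d\ge3$ and $\eta>0$. For points in $\{0,\dots,\Delta\}^d$, the problem of
Theorem~\ref{thm:main} can be solved exactly in $\Ot(n^{2-2/(\lceil d/2\rceil+1)+\eta})$ expected
time. For $d=3$ and $d=4$, this is $\Ot(n^{4/3+\eta})$.
\end{theorem}

\begin{theorem}\label{thm:euclid}
Fix $\eta>0$. For any $A,B\subset\R^2$ with $|A|=|B|=n$ and any $0<\eps\le1/2$, an
$\eps$-approximate Euclidean matching can be computed in $O(n^{1+\eta}\,\poly\{\log(1/\eps)\})$
expected time.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:dim} use only numbers of $O(\log(U\Delta))$ bits. The other
two results are for the real RAM with square roots and rounding.

\paragraph{Basics of Transportation:}
We merge coinciding points of $A$ and add their masses, and do the same in $B$. A point of $A$ and
a point of $B$ always count as different objects. We may assume $2\le n\le U$ and $\Delta\ge2$. It
is convenient to work with the scaled costs
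\[ c(a,b)=K\|a-b\|^p,\qquad K=100U. \]
Unless stated otherwise, $p=2$. For any function $g$ on $A\times B$, write
$g(f)=\sum f(a,b)g(a,b)$, and let $\OPT(g)$ be the minimum of $g(f)$ over all plans.

Given \emph{dual weights} $y(\cdot)$ on $A\cup B$, the \emph{slack} of a pair is
$s(a,b)=c(a,b)-y(a)-y(b)$. The weights are \emph{feasible} if no slack is negative. Every plan
satisfies
\begin{equation}\label{eq:gap}
c(f)=s(f)+\sum_{v}\mu(v)y(v).
\end{equation}
Thus $\OPT(s)$ is the \emph{duality gap} of $y$.

\section{Overview of our Approach}
We first recall two earlier algorithms and then describe ours.

\paragraph{Quadtree-Based RMS Matching:}
The algorithm of~\cite{LR21} stores the points in a quadtree. Inside each cell, it groups the
points into a small number of clusters whose members look alike from outside the cell. This
replaces the costs by approximate costs with a compact description. The replacement is made once,
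so the number of clusters has to grow polynomially with $1/\eps$.

\paragraph{Flows in Separable Graphs:}
Dong et al.~\cite{DGGLPSY} compute a minimum-cost flow in near-linear time if every subgraph with
$m$ edges has an efficiently computable balanced separator of size $O(\sqrt m)$. We use their
algorithm as a black box. It does not apply directly, since the complete bipartite graph is too
large and has no small separators.

\paragraph{Our Algorithm:}
We maintain feasible dual weights. In each phase, we replace the slacks by lower estimates that are
correct within a constant factor, up to an additive unit. We solve the transportation problem for
these estimates and add its optimal dual weights to ours. The weights stay feasible and the gap
shrinks by a constant factor. After logarithmically many phases, the plan is optimal.

The difficulty is to estimate all slacks with a small network. A slack can be tiny when its two
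points are far apart, so a quadtree is of no help. We use the power diagram of the current dual
weights instead. After lifting to $\R^3$, the points of $A$ lie above a set of planes, one for each
point of $B$, and slacks are vertical distances. Consider a region of the diagram with $k$ boundary
edges. We show that a polyhedron with $O(k)$ vertices fits between the points inside the region and
the planes outside it. Such a polyhedron splits into $O(k)$ simplices. Within one simplex, a slack
is a sum of four non-negative products, and it suffices to know each factor approximately. So,
viewed from outside, the points of the region fall into $\Ot(k)$ classes.

We split the diagram recursively with planar separators and keep one representative per class in
each region. The sum of $k^2$ over all regions is $\Ot(n)$, so we can afford to join all
representatives of two sibling regions. Finally, we lay out the network on two layers above a
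planar graph, where the algorithm of~\cite{DGGLPSY} applies.

\paragraph{Comparison with Earlier Techniques:}
Improving an approximate solution by reweighting is an old idea. It underlies cost
scaling~\cite{GT89} and the exact shortest path algorithm of Klein and Subramanian~\cite{KS97}, and
Zuzic~\cite{Zuz} gave a related boosting of dual solutions for transshipment. The link between
nested polytopes and non-negative factorizations comes from the theory of extended
formulations~\cite{Yan91,BFPS}. Our notion of closeness is essentially that of Macbeath regions and
the Hilbert metric~\cite{AM18}. The hierarchy of representatives plays the role of the clusters
in~\cite{LR21}, and the layout borrows from VLSI constructions~\cite{Lei80}. The new step is the
compression of the slacks of an arbitrary feasible dual solution.

\paragraph{Extensions and Open Problems:}
Our exact algorithm is not strongly polynomial: for real coordinates we obtain only
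Corollary~\ref{cor:real}. The power of the logarithm is large, and we have not tried to reduce it.
For $d\ge3$ we do not reach near-linear time. For even $d$, however, Lemma~\ref{lem:bcp} shows that
lowering the exponent in Theorem~\ref{thm:dim} would also lower the long-standing exponent
of~\cite{AESW} for bichromatic closest pair in $\R^{d-1}$, on integer inputs. We leave open whether
Theorem~\ref{thm:euclid} holds for $p\notin\{1,2\}$.

\paragraph{Organization:}
Section~\ref{sec:dist} defines a distance function that approximates the slacks.
Section~\ref{sec:alg} gives the algorithm, assuming that a suitable network can be built and
solved. Section~\ref{sec:net} supplies this network, and Section~\ref{sec:transform} treats real
coordinates. The main geometric lemma is proved in Section~\ref{sec:proofs}.
Section~\ref{sec:ext} proves Theorems~\ref{thm:dim} and~\ref{thm:euclid}.

\section{Our Distance Function}\label{sec:dist}
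In this section $d=2$, and $y(\cdot)$ is a fixed set of feasible integer dual weights of magnitude
$(U\Delta)^{O(1)}$. To avoid zeros, we approximate
\[ \sigma(a,b)=s(a,b)+1, \]
which lies between $1$ and some $S=(U\Delta)^{O(1)}$. We use standard $\Ot(n)$ time algorithms for
halfspace intersection in $\R^3$ and for planar point location~\cite{BCKO}. We also use the fact
that $m$ points in $\R^3$ can be preprocessed in $\Ot(m)$ time so that any affine function can be
minimized over them in $O(\log m)$ time~\cite{DK90}. We call this an \emph{extreme point query}.

\subsection{Lifting the Input}
As usual for power diagrams~\cite{Aur87}, put
\[ h(a)=K\|a\|^2-y(a)+1,\qquad L_b(x)=2K\langle b,x\rangle-K\|b\|^2+y(b). \]
Then $\sigma(a,b)=h(a)-L_b(a)$ is the height of the \emph{lifted point} $(a,h(a))$ above the graph
of $L_b$. For fixed $b$, this is an affine function of the lifted point. For fixed $a$, it is an
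affine function of $(b,K\|b\|^2-y(b))$.

Some planes may miss the upper envelope, so we first raise them. Let $\Omega=[-1,\Delta+1]^2$.

\begin{lemma}\label{lem:raise}
In $\Ot(n)$ time we can compute affine functions $L^*_b\ge L_b$ such that $L^*_b(a)\le h(a)$ for
all $(a,b)\in A\times B$, and each $L^*_b$ is strictly larger than all the others at some interior
point of $\Omega$.
\end{lemma}
\begin{proof}
For each $b$, use an extreme point query to find a point $a_b$ that minimizes $s(a,b)$. Let
$L'_b=L_b+s(a_b,b)$. Then $L'_b(a)\le h(a)-1$ for all $a\in A$, with equality at $a_b$. Define
$L^*_b=L'_b+1-\|b\|^2/(2\Delta^2)$. Since $\|b\|^2\le2\Delta^2$, we have $L^*_b\ge L_b$ and
$L^*_b(a)\le h(a)$. At the point $x=a_b+b/(2K\Delta^2)$, every $b'\in B$ satisfies
\[ L^*_{b'}(x)=L'_{b'}(a_b)+1+\frac{\|b\|^2-\|b-b'\|^2}{2\Delta^2}. \]
The first term is maximized by $b'=b$, and the last term is maximized only by $b'=b$.
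\end{proof}

Let $F=\max_b L^*_b$. The \emph{cell} of $b$ is the part of $\Omega$ where $F=L^*_b$. The cells are
convex polygons with non-empty interiors, and they form a subdivision of $\Omega$ of size $O(n)$.
We triangulate each cell with diagonals. We assign each $a\in A$ to a triangle $\tau(a)$ that
contains it, and each $b\in B$ to a triangle $\tau(b)$ of its cell.

\subsection{Separator Decomposition}
A \emph{boundary edge} of a set $R$ of triangles is an edge shared by a triangle in $R$ and a
triangle not in $R$. We build a binary tree $\T$ in which every node $t$ has a set $R_t$ of
triangles and a set $X_t\subseteq A\cup B$. Let $k_t$ be the number of boundary edges of $R_t$.

The root has all the triangles. Suppose that $|R_t|\ge2$. The adjacency graph of $R_t$ is planar
and has degree at most $3$. We compute a planar separator~\cite{LT79} and distribute its vertices
between the two sides. This splits $R_t$, in linear time, into two sets of size at most
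$\frac23|R_t|$ that share $m_t=O(\sqrt{|R_t|})$ edges. These sets form the children of $t$. For the
nodes created in this way, $X_t$ consists of all points assigned to triangles of $R_t$.

If $R_t$ is a single triangle and $|X_t|\ge2$, we split $X_t$ arbitrarily into two halves and give
each child one half and the same triangle. Every leaf therefore has at most one point. The tree has
$O(n)$ nodes and height $H=O(\log n)$.

\begin{lemma}\label{lem:sumsq}
$\sum_t k_t^2=O(n\log^3n)$.
\end{lemma}
\begin{proof}
Nodes with a single triangle have $k_t\le3$ and contribute $O(n)$. For any other node $t$, each
boundary edge of $R_t$ is one of the $m_u$ edges cut at a proper ancestor $u$. Let $k_{t,u}$ count
those cut at $u$. By the Cauchy--Schwarz inequality, $k_t^2\le H\sum_u k_{t,u}^2$. An edge cut at
$u$ is a boundary edge of at most $2H$ such nodes $t$, and $k_{t,u}\le m_u$. Hence
$\sum_t k_{t,u}^2\le2Hm_u^2$. Finally, $\sum_u m_u^2=O(\sum_u|R_u|)=O(nH)$, where $u$ ranges over
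the nodes with at least two triangles.
\end{proof}

\subsection{Representatives}
Let $\delta=1/(3H)$. Two points $a,a'\in A\cap X_t$ are \emph{$t$-close} if
\[ (1+\delta)^{-1}\le\sigma(a,b)/\sigma(a',b)\le1+\delta\qquad\text{for all }b\in B\setminus X_t. \]
For two points of $B\cap X_t$, the definition is the same with $A$ and $B$ exchanged.

We choose sets $P_t\subseteq X_t$ of \emph{representatives} from the bottom up. At a leaf,
$P_t=X_t$. At a node $t$ with children $t'$ and $t''$, we scan $P_{t'}\cup P_{t''}$. If the current
point $v$ is $t$-close to a point already in $P_t$, we let $\rep_t(v)$ be such a point. Otherwise,
we add $v$ to $P_t$ and set $\rep_t(v)=v$. The following bound is proved in
Section~\ref{sec:proofs}.

\begin{lemma}\label{lem:reps}
For every node $t$, $|P_t|=\Ot(k_t+1)$.
\end{lemma}

\begin{lemma}\label{lem:build}
We have $\sum_t|P_t|^2=\Ot(n)$, and all sets $P_t$ and maps $\rep_t$ can be computed in $\Ot(n)$
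time.
\end{lemma}
\begin{proof}
The sum is bounded by Lemmas~\ref{lem:sumsq} and~\ref{lem:reps}. Node $t$ performs at most
$(|P_{t'}|+|P_{t''}|)^2$ closeness tests, so it suffices to perform one test in $\Ot(1)$ time. We
preprocess $A\cap X_u$ and $B\cap X_u$ for extreme point queries at every node $u$, in $\Ot(n)$
total time. The complement of $X_t$ is a union of at most $H$ sets $X_u$. The expression
$(1+\delta)\sigma(a',b)-\sigma(a,b)$ is affine in $(b,K\|b\|^2-y(b))$, so $H$ queries decide whether
it is non-negative on $B\setminus X_t$. The other inequality, and the test for points of $B$, are
symmetric.
\end{proof}

\subsection{Distance Function}
For a point $v$ and a node $t$ with $v\in X_t$, define $v^t\in P_t$ as follows. If $t$ is a leaf,
then $v^t=v$. Otherwise $v^t=\rep_t(v^{t'})$, where $t'$ is the child with $v\in X_{t'}$. Given
$(a,b)\in A\times B$, let $t'$ and $t''$ be the sibling nodes with $a\in X_{t'}$ and
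$b\in X_{t''}$. We define
\[ \ts(a,b)=\sigma(a^{t'},b^{t''}). \]

\begin{lemma}\label{lem:distort}
For every pair $(a,b)$, $\sigma(a,b)/2\le\ts(a,b)\le2\sigma(a,b)$.
\end{lemma}
\begin{proof}
We pass from $a$ to $a^{t'}$ in at most $H$ steps. Each step replaces a point by a $u$-close point,
for some $u$ with $X_u\subseteq X_{t'}$. Since $b\notin X_{t'}$, each step changes
$\sigma(\cdot,b)$ by a factor of at most $1+\delta$. Since $a^{t'}\notin X_{t''}$, we can then pass
from $b$ to $b^{t''}$ in the same way. The total factor is at most
$(1+\delta)^{2H}\le e^{2/3}<2$.
\end{proof}

\section{Algorithm}\label{sec:alg}
This section applies to any fixed $d$ and to $p\in\{1,2\}$. All costs are at most $C=Kd\Delta^2$.

\paragraph{Slack Networks:}
A \emph{slack network} for feasible weights $y(\cdot)$ is a directed acyclic graph of size
$n^{O(1)}$ whose vertices include $A$ and $B$, with the following properties.
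\begin{itemize}
\item[(N1)] Every arc has an integer length between $0$ and $\max s$.
\item[(N2)] For each $(a,b)\in A\times B$ there is exactly one path from $a$ to $b$, and it has
$O(\log n)$ arcs.
\item[(N3)] The length $\ell(a,b)$ of this path satisfies $s(a,b)/8-1\le\ell(a,b)\le s(a,b)$.
\end{itemize}
We will always obtain (N3) by the following rounding:
\begin{equation}\label{eq:round}
\text{if }\ \sigma/2\le\ts\le2\sigma,\ \text{ then }\ s/8-1\le\lfloor\ts/4\rfloor\le s.
\end{equation}
The lower bound is immediate. The upper bound holds since $\lfloor(s+1)/2\rfloor\le s$ for every
real $s\ge0$.

To \emph{solve} a slack network is to compute an integral minimum-cost flow in it, where $a$
supplies $\mu(a)$ units, $b$ demands $\mu(b)$ units, and arcs have no capacities.

\begin{lemma}\label{lem:duals}
Given a solved slack network with $m$ arcs, we can compute in $\Ot(m)$ expected time an integral
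plan $f$ and integer weights $z(\cdot)$, of magnitude $O(m\max s)$, such that
$z(a)+z(b)\le\ell(a,b)$ for all pairs, with equality whenever $f(a,b)>0$. Consequently,
$\sum_v\mu(v)z(v)=\ell(f)=\OPT(\ell)$.
\end{lemma}
\begin{proof}
Decompose the flow greedily into paths from $A$ to $B$. Each path exhausts an arc, a supply or a
demand, and has $O(\log n)$ arcs. This gives $f$ in $\Ot(m)$ time. The residual graph contains
every arc, and also the reverse of every arc with positive flow, with negated length. It has no
negative cycle, since the flow is optimal. Add a source with zero-length arcs to all vertices, and
compute the distances $\pi(\cdot)$ from it. For integer lengths of magnitude at most $W$, this
takes $O(m\,\poly\{\log m,\log W\})$ expected time~\cite{BNW22}. Along any arc, $\pi$ increases by
at most the length of the arc, with equality if the arc carries flow. Set $z(a)=-\pi(a)$ and
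$z(b)=\pi(b)$. The last claim follows by summing over any plan.
\end{proof}

\paragraph{Phases:}
We start with $y=0$ and execute $J+1$ phases, where $J=\lceil8\ln C\rceil$. A phase has three steps.
\begin{itemize}
\item Build a slack network for $y(\cdot)$ and solve it.
\item Compute $f$ and $z(\cdot)$ by Lemma~\ref{lem:duals}.
\item Set $y(v)\leftarrow y(v)+z(v)$ for every point $v$.
\end{itemize}
We return the plan $f$ of the last phase.

\paragraph{Invariants:}
After $i$ phases, the following hold.
\begin{itemize}
\item[(I1)] The weights are feasible, and every slack is at most $2^iC$.
\item[(I2)] The duality gap is at most $(7/8)^iUC+8U$.
\end{itemize}

\subsection{Analysis of the Algorithm}
\begin{lemma}\label{lem:inv}
The algorithm maintains (I1) and (I2).
\end{lemma}
\begin{proof}
Both hold initially. In a phase, the new slack of a pair is $s(a,b)-z(a)-z(b)$, which is at least
$s(a,b)-\ell(a,b)\ge0$. For the upper bound, choose $a'$ and $b'$ with $f(a,b')>0$ and $f(a',b)>0$.
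Then
\[ z(a)+z(b)=\ell(a,b')+\ell(a',b)-z(a')-z(b')\ge-\ell(a',b')\ge-\max s, \]
so the largest slack at most doubles.

Let $g=\OPT(s)$ be the gap before the phase. By~\eqref{eq:gap}, the phase lowers the gap by
$\sum_v\mu(v)z(v)=\ell(f)$. By (N3), $\ell(f)\ge s(f)/8-U\ge g/8-U$. The new gap is therefore at
most $7g/8+U$, which gives (I2).
\end{proof}

\begin{lemma}\label{lem:final}
The returned plan satisfies $w_p(f)<w_p(f^*)+1$, where $f^*$ is an optimal plan. For $p=2$, it is
optimal. All dual weights and slacks that occur have magnitude $(U\Delta)^{O(1)}$.
\end{lemma}
\begin{proof}
At the start of the last phase, the gap is $g\le9U$. By (N3), $\ell(f)=\OPT(\ell)\le g$, and so
$s(f)\le8(\ell(f)+U)\le80U$. By~\eqref{eq:gap} and feasibility, $c(f)\le\OPT(c)+80U$. Dividing by
$K=100U$ gives the first claim. For $p=2$, both $w_2(f)$ and $w_2(f^*)$ are integers. The last
claim follows from (I1), Lemma~\ref{lem:duals} and $2^J=C^{O(1)}$.
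\end{proof}

There are $\Ot(1)$ phases. Theorem~\ref{thm:main} therefore follows from the next lemma, which we
prove in Section~\ref{sec:net}.

\begin{lemma}\label{lem:network}
For $d=p=2$, a slack network with $\Ot(n)$ arcs can be built and solved in $\Ot(n)$ expected time.
\end{lemma}

\section{The Flow Network}\label{sec:net}
\subsection{Vertices and Arcs}
The network $\N$ has a vertex $(v,t)$ for every node $t$ of $\T$ and every $v\in P_t$. We identify
each input point $v$ with the vertex $(v,t)$ of its leaf. Every internal node $t$ creates the
following arcs, for each child $t'$ with sibling $t''$.
\begin{itemize}
\item \emph{Up arcs:} $(a,t')\to(\rep_t(a),t)$ of length $0$, for $a\in A\cap P_{t'}$.
\item \emph{Down arcs:} $(\rep_t(b),t)\to(b,t')$ of length $0$, for $b\in B\cap P_{t'}$.
\item \emph{Bridge arcs:} $(a,t')\to(b,t'')$ of length $\lfloor\sigma(a,b)/4\rfloor$, for
$a\in A\cap P_{t'}$ and $b\in B\cap P_{t''}$.
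\end{itemize}
A path from $a$ to $b$ consists of up arcs, one bridge arc and down arcs. The bridge arc must be
created at the lowest common ancestor of $a$ and $b$. So the path is unique, and its length is
$\lfloor\ts(a,b)/4\rfloor$. By Lemma~\ref{lem:distort} and~\eqref{eq:round}, $\N$ is a slack
network. By Lemma~\ref{lem:build}, it has $\Ot(n)$ arcs and can be built in $\Ot(n)$ time.

\subsection{A Two-Layer Layout}
We use the following result, which is the case $\alpha=1/2$ of the corollary on separable graphs
in~\cite{DGGLPSY}.

\begin{theorem}[Dong et al.~\cite{DGGLPSY}]\label{thm:dong}
Let $\mathcal C$ be a class of graphs that is closed under taking subgraphs. Suppose that, for every
graph in $\mathcal C$ with $m$ edges, we can find in $O(m)$ time a set of $O(\sqrt m)$ vertices
whose removal leaves two mutually non-adjacent parts with at most $2m/3$ edges each. Then, for a
graph in $\mathcal C$ with integer demands, capacities and costs bounded by $W$, a minimum-cost flow
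can be computed in $O(m\,\poly\{\log m,\log W\})$ expected time.
\end{theorem}

We may take the flow to be integral, since a fractional flow can be rounded in $O(m\log m)$ time
without increasing its cost~\cite{KP15}.

The bridge arcs prevent us from applying Theorem~\ref{thm:dong} to $\N$ itself. Call a directed
graph \emph{two-layered} if its degree is at most $8$, its vertices are named by pairs $(x,0)$ and
$(x,1)$, and identifying $(x,0)$ with $(x,1)$ for all $x$ gives a planar graph. We call this planar
graph the \emph{shadow}.

\begin{lemma}\label{lem:twolayer}
Two-layered graphs satisfy the hypothesis of Theorem~\ref{thm:dong}.
\end{lemma}
\begin{proof}
The class is closed under subgraphs. Ignoring isolated vertices, the shadow of a graph with $m$
arcs has at most $2m$ vertices. Give each of them a weight equal to the number of arcs whose tail
maps to it. The weighted planar separator theorem~\cite{LT79} finds, in linear time, $O(\sqrt m)$
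vertices whose removal leaves two parts of weight at most $2m/3$. Take their preimages.
\end{proof}

\begin{lemma}\label{lem:layout}
In $\Ot(n)$ time we can build a two-layered graph $\N'$ from which $\N$ is obtained by contracting
disjoint trees, where each tree edge is a pair of opposite arcs of length $0$.
\end{lemma}
\begin{proof}
In this proof, an \emph{edge} is a pair of opposite arcs of length $0$. Fix an order on each $P_t$.
For a node $t$ with children $t'$ and $t''$, list the vertices of $\N$ at $t$, then those at $t'$,
and then those at $t''$. For a leaf, list only its own vertex, if it has one. Let $n_t$ be the
length of the list.

The \emph{box} of $t$ has vertices $(t,i,j,0)$ and $(t,i,j,1)$ for $1\le i,j\le n_t$, where the last
coordinate is the layer. The $i$th vertex of the list is represented by a \emph{wire}. This wire
consists of a path of edges along row $i$ of layer $0$, a path of edges along column $i$ of layer
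$1$, and an edge between $(t,i,i,0)$ and $(t,i,i,1)$. The wires are disjoint trees. If $t$ creates
an arc from the $i$th to the $j$th vertex of its list, we add the arc $(t,i,j,0)\to(t,i,j,1)$ with
the same length. It leads from wire $i$ to wire $j$.

A vertex of $\N$ at a non-root node has two wires, one in the box of that node and one in the box
of its parent. We join the first vertices of their rows by an edge. Contracting all edges gives
$\N$. The size of $\N'$ is $O(\sum_t n_t^2)=\Ot(n)$. Each vertex has at most four neighbors, so its
degree is at most $8$.

The shadow of a box is a square grid. The \emph{terminals} of $t$ are the first $|P_t|$ vertices in
the first column of this grid. We claim that the shadow of the subtree of $t$ can be drawn in a
disk, with the terminals of $t$ in order on the boundary. Draw the grid of $t$. Each child is
joined to it by an order-preserving matching between the child's terminals and an interval of the
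first column. The two intervals are disjoint from each other and from the terminals of $t$. By
induction, we can place the disk of each child next to its interval, reflected if necessary, and
draw the matching without crossings. The terminals of $t$ remain on the outer face. This proves the
claim, so the shadow is planar.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:network}]
Give every arc of $\N'$ capacity $U$, and place the supply or demand of each point on its tree. A
flow in $\N'$ contracts to a flow in $\N$ of the same cost. Conversely, $\N$ is acyclic, so a flow
in $\N$ sends at most $U$ units through each vertex. It therefore extends to $\N'$ at no extra cost.
By Lemmas~\ref{lem:twolayer} and~\ref{lem:layout}, Theorem~\ref{thm:dong} solves $\N$ in $\Ot(n)$
expected time.
\end{proof}

\section{Transforming Input}\label{sec:transform}
We now reduce real coordinates in the plane to integer coordinates by a standard rounding argument.

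\begin{lemma}\label{lem:transform}
Let $p\in\{1,2\}$ and $A,B\subset\R^2$ with $|A|=|B|=n$. In $O(n\log n)$ time we can produce integer
instances with $2n$ points in total and $\Delta=O(n^4/\eps)$, such that solutions with the
guarantee of Lemma~\ref{lem:final} combine into an $\eps$-approximate matching.
\end{lemma}
\begin{proof}
For $\lambda\ge0$, let $G_\lambda$ be the graph on $A\cup B$ that joins points at distance at most
$\lambda$. Fix the least $\lambda$ for which every component of $G_\lambda$ has equally many points
of $A$ and of $B$. It can be read off a Euclidean minimum spanning tree, which takes $O(n\log n)$
time to compute~\cite{BCKO}. If $\lambda=0$, we match coinciding points.

Otherwise, let $M^*$ be optimal. Every perfect matching has an edge of length at least $\lambda$,
so $w_p(M^*)\ge\lambda^p$. Matching within components gives $w_p(M^*)\le n(2n\lambda)^p$. Hence no
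edge of $M^*$ is longer than $2n^2\lambda$. Our instances are the components of $G_{2n^2\lambda}$.
No edge of $M^*$ joins two of them, and each has diameter at most $4n^3\lambda$. We round all
coordinates down to multiples of $\xi=\eps\lambda/(9n)$, translate each instance, and use $\xi$ as
the unit. Rounding changes each edge length by at most $\sqrt2\,\xi$.

Let $M$ be the union of the solutions. If $p=2$, the solutions are optimal, and rounding changes
$\sqrt{w_2}$ of any matching by at most $\sqrt{2n}\,\xi$. Thus
\[ \sqrt{w_2(M)}\le\sqrt{w_2(M^*)}+2\sqrt{2n}\,\xi\le(1+\eps/3)\sqrt{w_2(M^*)}, \]
and $(1+\eps/3)^2\le1+\eps$. If $p=1$, each of the at most $n$ instances adds an error of at most
$\xi$. Thus $w_1(M)\le w_1(M^*)+(1+2\sqrt2)n\xi\le(1+\eps)w_1(M^*)$.
\end{proof}

Together with Theorem~\ref{thm:main}, this proves Corollary~\ref{cor:real}.

\section{Power Diagram Proofs}\label{sec:proofs}
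We prove Lemma~\ref{lem:reps} in three steps. We first show that a short non-negative factorization
yields few classes. We then obtain such factorizations from a polyhedron between the points and the
planes. Finally, we construct this polyhedron.

\begin{lemma}\label{lem:classes}
Let $j$ be a constant and $0<\delta\le1$. Suppose that
$\sigma'(a,b)=\sum_{i=1}^j\lambda_i(a)q_i(b)$ on $A'\times B'$, where all $\lambda_i$ and $q_i$ are
non-negative and $1/2\le\sigma'\le2S$. Then $A'$ can be partitioned into
$O((\delta^{-1}\log(2S))^j)$ classes such that $\sigma'(a,b)\le(1+\delta)\sigma'(a',b)$ whenever
$a$ and $a'$ are in the same class and $b\in B'$.
\end{lemma}
\begin{proof}
Discard the terms with $q_i\equiv0$ and rescale the others so that $\max_bq_i(b)=1$. Then
$0\le\lambda_i\le2S$. Let $\gamma=\delta/(2j+1)$, and classify $a$ by the integers
$\lfloor\log_{1+\gamma}(1+\lambda_i(a))\rfloor$. Points in the same class satisfy
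$\lambda_i(a)-\lambda_i(a')\le\gamma(1+\lambda_i(a'))$. Therefore
\[ \sigma'(a,b)-\sigma'(a',b)\le\gamma\,(j+\sigma'(a',b))\le\gamma(2j+1)\,\sigma'(a',b).\qedhere \]
\end{proof}

Let $A'\subseteq A$ and $B'\subseteq B$. A finite set $W\subset\R^2\times\R$, not contained in a
vertical plane, is a \emph{fence} for $(A',B')$ if the following hold.
\begin{itemize}
\item[(F1)] For every $a\in A'$, the lifted point $(a,h(a))$ lies on or vertically above a point of
$\conv(W)$.
\item[(F2)] For every $b\in B'$ and $(x,z)\in W$, we have $z\ge L_b(x)$.
\end{itemize}

\begin{lemma}\label{lem:fenceclasses}
Let $\delta=1/(3H)$ and let $W$ be a fence for $(A',B')$. Then $A'$ can be partitioned into
$\Ot(|W|)$ classes such that, for each $b\in B'$, the values of $\sigma(\cdot,b)$ on a class are
within a factor $1+\delta$ of each other. The same holds with $A'$ and $B'$ exchanged.
\end{lemma}
\begin{proof}
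In $\R^4$, let $u_a=(1,a,h(a))$ and $v_b=(K\|b\|^2-y(b),-2Kb,1)$, so that
$\sigma(a,b)=\langle u_a,v_b\rangle$. Let $\Gamma$ be the cone generated by $(0,0,0,1)$ and the
vectors $(1,x,z)$ with $(x,z)\in W$. By (F1), $u_a\in\Gamma$ for $a\in A'$. By (F2), $v_b$ lies in
the dual cone $\Gamma^*$ for $b\in B'$.

The cone $\Gamma$ is pointed and full-dimensional. It is thus a cone over a $3$-dimensional
polytope with at most $|W|+1$ vertices, and $\Gamma^*$ is a cone over the polar polytope. By
Euler's formula, both polytopes have $O(|W|)$ faces and split into $O(|W|)$ tetrahedra. So each of
$\Gamma$ and $\Gamma^*$ is a union of $O(|W|)$ cones with four generators.

Consider the points $a$ for which $u_a$ lies in one such cone, with generators
$g_1,\dots,g_4\in\Gamma$. Writing $u_a=\sum_i\lambda_i(a)g_i$ with $\lambda_i(a)\ge0$ gives
$\sigma(a,b)=\sum_i\lambda_i(a)\langle g_i,v_b\rangle$, and all factors are non-negative.
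Lemma~\ref{lem:classes} splits these points into $\Ot(1)$ classes. For $B'$, use the cones that
cover $\Gamma^*$ in the same way.
\end{proof}

\begin{lemma}\label{lem:fence}
Let $R$ be a set of triangles with $k\ge1$ boundary edges. Then there is a fence of size $O(k)$ for
$A'=\{a:\tau(a)\in R\}$ and $B'=\{b:\tau(b)\notin R\}$.
\end{lemma}
\begin{proof}
Let $Z$ be the union of the closed triangles in $R$, and $Z'$ the union of the other triangles. The
triangles around any vertex are connected through edges at that vertex. Hence $Z\cap Z'$ is exactly
the union of the boundary edges. For each boundary edge $e$, choose $b_e\in B$ with $L^*_{b_e}=F$ on
$e$, and let
\[ G=\max_eL^*_{b_e}. \]
Then $G\le F$ everywhere, and $G=F$ on every boundary edge.

We first show that
\begin{equation}\label{eq:shield}
L^*_b(x)\le G(x)\qquad\text{for all }b\in B'\text{ and }x\in Z.
\end{equation}
Let $x_0$ be an interior point of $\tau(b)$, so that $x_0\notin Z$. The segment from $x_0$ to $x$
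lies in $\Omega=Z\cup Z'$. It therefore contains a point $x_1\ne x_0$ of some boundary edge $e$. The
affine function $L^*_{b_e}-L^*_b$ is at most $0$ at $x_0$, because $L^*_b(x_0)=F(x_0)$. It is at
least $0$ at $x_1$, because $L^*_{b_e}(x_1)=F(x_1)$. So it is at least $0$ at $x$, which
proves~\eqref{eq:shield}.

The function $G$ is a maximum of at most $k$ affine functions, so it subdivides $\Omega$ into convex
polygons with $O(k)$ vertices in total. Let $V$ consist of those vertices that lie in $Z$, together
with the endpoints of the boundary edges. Let $W=\{(x,G(x)):x\in V\}$. Since $V\subseteq Z$ and
$L_b\le L^*_b$, property (F2) follows from~\eqref{eq:shield}.

For (F1), we claim that each $x\in Z\setminus V$ is in the relative interior of a segment in $Z$ on
which $G$ is affine. If $x$ lies on a boundary edge, that edge is such a segment. Otherwise
$x\notin Z'$, so $Z$ contains a neighborhood of $x$ in $\Omega$. As $x$ is not a vertex of the
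subdivision given by $G$, it is in the relative interior of an edge or a polygon of that
subdivision. This again gives such a segment.

It follows that all extreme points of the convex hull of the compact set $\{(x,G(x)):x\in Z\}$
belong to $W$. So $\conv(W)$ contains this set, and in particular $W$ is not in a vertical plane.
Each $a\in A'$ lies in $Z$, and $h(a)\ge F(a)\ge G(a)$ by Lemma~\ref{lem:raise}. This proves (F1).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:reps}}
At the root, closeness holds vacuously and $|P_t|\le2$. At any other node, no two points of $P_t$
are $t$-close. By Lemma~\ref{lem:fenceclasses}, it suffices to find fences of size $O(k_t+1)$ for
the two pairs
\[ (A\cap X_t,\ B\setminus X_t)\qquad\text{and}\qquad(A\setminus X_t,\ B\cap X_t). \]
If $X_t$ consists of all points assigned to $R_t$, we apply Lemma~\ref{lem:fence} to $R_t$ and to
its complement.

Otherwise, $R_t$ is a single triangle $\tau$. Let $W_\tau$ be the three points $(x,F(x))$ over the
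corners of $\tau$. This set satisfies (F2) for all of $B$. Since $F$ is affine on $\tau$, it
satisfies (F1) for all $a$ with $\tau(a)=\tau$. So $W_\tau$ is a fence for the first pair. For the
second pair, we add $W_\tau$ to the fence that Lemma~\ref{lem:fence} gives for the complement of
$\{\tau\}$.\qed

\section{Higher Dimensions and Euclidean Costs}\label{sec:ext}
In this section we give up separators. We solve slack networks with the general algorithm
of~\cite{vdB23}, which takes $m^{1+o(1)}\poly\{\log W\}$ time for $m$ arcs and integer data bounded
by $W$. By Section~\ref{sec:alg}, it remains to build a small slack network for given feasible
weights. As before, $\sigma=s+1\le S$.

Call $A'\times B'$ a \emph{block} if we are given a function $\sigma'$ on it that is a sum of $O(1)$
non-negative products, as in Lemma~\ref{lem:classes}, with
$\frac34\sigma\le\sigma'\le\frac54\sigma$. Its \emph{size} is $|A'|+|B'|$. A single pair is a block.

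\begin{lemma}\label{lem:blocks}
Given a partition of $A\times B$ into blocks of total size $m$, we can build a slack network with
$\Ot(m)$ arcs in $\Ot(m)$ time.
\end{lemma}
\begin{proof}
In each block, compute the classes from the proof of Lemma~\ref{lem:classes}, with $\delta=1/2$.
For each class, pick a member $a_0$ and create a new vertex. Add arcs of length $0$ from the members
of the class to this vertex. Add an arc of length $\lfloor\sigma'(a_0,b)/4\rfloor$ from it to each
$b\in B'$. Every member $a$ satisfies $\sigma(a,b)/2\le\sigma'(a_0,b)\le2\sigma(a,b)$,
so~\eqref{eq:round} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dim}}
Let $k=\lceil d/2\rceil$, and define $h$ and $L_b$ as before. We use Matou\v{s}ek's shallow
cuttings~\cite{Mat92} in the following form. For any constant $r$ and any $m\ge r$ hyperplanes in
$\R^{d+1}$, one can compute in $O(m)$ time a set of $O(r^k)$ simplices that cover the region above
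all the hyperplanes, such that at most $m/r$ hyperplanes cross the interior of any one simplex. The
constant in $O(r^k)$ depends only on $d$. We may assume that the simplices are bounded, by clipping
them to a box around the lifted points and triangulating.

Consider a subproblem $A'\times B'$. Compute such a cover for the graphs of $L_b$, $b\in B'$, and
assign each lifted point of $A'$ to a simplex that contains it. Fix a simplex with vertices
$(x_i,z_i)$. If it contains a lifted point and is not crossed by the graph of $L_b$, then it lies on
or above that graph. In barycentric coordinates,
\[ \sigma(a,b)=\sum_{i=1}^{d+2}\lambda_i(a)\,\bigl(z_i-L_b(x_i)\bigr), \]
with non-negative factors. So the points of the simplex and the hyperplanes that do not cross it
form a block. We recurse on the points of the simplex and the crossing hyperplanes.

We alternate the roles of $A$ and $B$, as in~\cite{AESW}. Suppose that $|A'|,|B'|\le N$, where $N$
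is a power of $r^{k+1}$. After the step above, we split the point sets of the simplices into groups
of size at most $N/r^k$. This leaves $O(r^k)$ subproblems, each with at most $N/r^k$ points of $A$
and $N/r$ points of $B$. Since $\sigma$ is symmetric in form, we can repeat the step with $A$ and
$B$ exchanged. This leaves $O(r^{2k})$ subproblems with at most $N/r^{k+1}$ points on each side.
Whenever one side has fewer than $r$ points, we stop and make every pair a block.

The total size of the blocks and the construction time thus satisfy
\[ T(N)\le\beta\,r^{2k}\,T(N/r^{k+1})+\Ot(N), \]
where $\beta$ depends only on $d$. For a sufficiently large constant $r$, we get
$T(n)=\Ot(n^{2k/(k+1)+\eta/2})$. Lemmas~\ref{lem:blocks} and~\ref{lem:final} complete the
proof.\qed

\medskip
For even $d$, this exponent equals that of the bichromatic closest pair algorithm of~\cite{AESW} in
$\R^{d-1}$. The next lemma relates the two problems. Rohatgi~\cite{Roh19} gave a reduction in the
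same spirit for Euclidean matching in high dimensions.

\begin{lemma}\label{lem:bcp}
The smallest distance between two sets $P,Q\subset\{0,\dots,\Delta\}^{d-1}$ can be found with
$O(\log\Delta)$ exact RMS matching computations in $\R^d$, each on $|P|+|Q|$ points per side with
integer coordinates $O(\Delta^2)$.
\end{lemma}
\begin{proof}
By binary search, it suffices to decide, for an integer $\theta\ge1$, whether some pair has
$\|p-q\|^2<\theta$. Let $A=(P\times\{0\})\cup(Q\times\{1\})$ and
$B=(P\times\{\theta\})\cup(Q\times\{0\})$. Let $M_0$ match the two copies of each point. Any perfect
matching $M$ has an even number $2j$ of \emph{mixed} edges, which join a copy of a point $p\in P$
to a copy of a point $q\in Q$. The last coordinate contributes
$j((\theta-1)^2-\theta^2-1)=-2j\theta$ to $w_2(M)-w_2(M_0)$. So this difference is at least the sum
of $\|p-q\|^2-\theta$ over the mixed edges, with equality when $M$ only swaps one pair $p,q$. Hence
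$M_0$ is optimal if and only if no pair has $\|p-q\|^2<\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:euclid}}
By Lemmas~\ref{lem:transform}, \ref{lem:final} and~\ref{lem:blocks}, it suffices to partition
$A\times B$ into blocks of total size $\Ot(n^{1+\eta/2})$, in the same expected time. We multiply
the coordinates by $K$, so that $s(a,b)=\|a-b\|-y(a)-y(b)$. The role of the power diagram is now
played by an additively weighted Voronoi diagram, which we linearize in the manner of~\cite{Aur87}.

\paragraph{Adjusting the Weights:}
Compute $\bar y(b)=\min_a(\|a-b\|-y(a))$ for all $b$ in $\Ot(n)$ time, by point location in the
weighted Voronoi diagram of $A$~\cite{For87}. The function $\bar y$ is $1$-Lipschitz, and
$\bar y\ge y$ on $B$. Let $\omega=(1-\beta)\bar y-1/2$, where $\beta=1/(2+2\max|\bar y|)$. Then
$\bar y-1\le\omega\le\bar y$, and
\begin{equation}\label{eq:lip}
|\omega(b)-\omega(b')|<\|b-b'\|\qquad\text{for }b\ne b'.
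\end{equation}
Fix $b_0\in B$ and let $g_b(x)=(\|x-b\|-\omega(b))-(\|x-b_0\|-\omega(b_0))$. Then
\begin{equation}\label{eq:three}
\sigma(a,b)=\bigl[\|a-b_0\|-\omega(b_0)-y(a)\bigr]+\bigl[\omega(b)-y(b)+1\bigr]+g_b(a).
\end{equation}
Both brackets are non-negative. The first depends only on $a$ and the second only on $b$. It
remains to factor $g_b(a)$.

\paragraph{Linearization:}
Let $\omega_b=\omega(b)-\omega(b_0)$ and $\kappa_b=\|b-b_0\|^2-\omega_b^2$. By~\eqref{eq:lip},
$\kappa_b>0$ for $b\ne b_0$. For $u\in\R^2$, define the affine functions
\[ T_b(u)=2\bigl(\langle u,b-b_0\rangle+\omega_b\bigr)/\kappa_b\quad(b\ne b_0),\qquad T_{b_0}=0. \]
Write $x=b_0+\rho u$ with $\rho\ge0$ and $\|u\|=1$. Expanding $\|x-b\|^2-(\rho+\omega_b)^2$ in two
ways gives
\begin{equation}\label{eq:lin}
g_b(x)\,\bigl(2\|x-b\|-g_b(x)\bigr)=\kappa_b\bigl(1-\rho T_b(u)\bigr).
\end{equation}
For $b\neq b_0$, the second factor on the left is at least $\|b-b_0\|+\omega_b>0$. So $g_b(x)\ge0$
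if and only if $\rho T_b(u)\le1$.

We also need the following fact: \emph{if $b\ne b_1$, then $T_{b_1}-T_b$ takes both signs on the
unit circle.} To see this, let $Q(x,z)=\|x\|^2-z^2$ and $p_b=(b-b_0,\omega_b)$. Let
$\hat p_b=p_b/\kappa_b$ for $b\ne b_0$, and $\hat p_{b_0}=0$. Then
$T_b(u)=2\langle\hat p_b,(u,1)\rangle$, so the fact is equivalent to
$Q(\hat p_{b_1}-\hat p_b)>0$. If one of the two points is $b_0$, this value is $1/\kappa_b$ or
$1/\kappa_{b_1}$. Otherwise, since $Q(p_b)=\kappa_b$, it equals
$Q(p_{b_1}-p_b)/(\kappa_{b_1}\kappa_b)$, which is positive by~\eqref{eq:lip}.

\paragraph{Sectors:}
Each pair of coinciding points is made a block. A quadtree-based WSPD~\cite{HP11} partitions the
other pairs into products $A'\times B'$, with each point in $O(\log\Delta)$ of them. We choose the
separation so that $A'$ and $B'$ have diameter at most $D/20$, where $D$ is the length of one fixed
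pair in $A'\times B'$.

Fix such a product and a set $Y\subseteq B'$. Consider the Voronoi diagram of $Y$ for the distances
$\|x-b\|-\omega(b)$. The cell of $b_0\in Y$ is $\{b_0+\rho u:\rho T_b(u)\le1\text{ for all }b\in
Y\}$. Divide the unit circle into closed arcs $I$, of positive length at most $\pi/2$, on each of
which a single function $T_{b_1}$ with $b_1\in Y$ is largest. Note that $T_{b_1}\ge T_{b_0}=0$ on
$I$. This covers the cell with \emph{sectors}
\[ \Sigma=\{b_0+\rho u:\ u\in I,\ \rho\ge0,\ \rho T_{b_1}(u)\le1\}. \]
Each maximal arc with $b_1\ne b_0$ corresponds to an edge of the diagram, and the diagram has
$O(|Y|)$ edges~\cite{For87}. So $O(|Y|)$ sectors cover the plane. We say that $b\in B'$
\emph{conflicts} with $\Sigma$ if $g_b$ is negative somewhere on $\Sigma$. No point of $Y$ does.

\begin{lemma}\label{lem:sector}
The points of $A'\cap\Sigma$ and the points of $B'$ that do not conflict with $\Sigma$ form a block.
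\end{lemma}
\begin{proof}
Let $b$ be a non-conflicting point, and let $\Phi_b=T_{b_1}-T_b$. For $u\in I$, every $\rho\ge0$
with $\rho T_{b_1}(u)\le1$ satisfies $\rho T_b(u)\le1$. As $T_{b_1}(u)\ge0$, this gives $\Phi_b\ge0$
on $I$.

Let $q_1$ and $q_2$ be the endpoints of $I$, and let $q_3$ be the point where the tangents at $q_1$
and $q_2$ meet. We claim that $\Phi_b(q_3)\ge0$. This is clear if $b=b_1$. Otherwise, by the fact
above, $\Phi_b$ is negative at a point $u'$ of the circle, and $u'\notin I$. The segment from $u'$
to $q_3$ crosses $I$, where $\Phi_b\ge0$. Since $\Phi_b$ is affine, the claim follows.

The arc $I$ lies in the triangle $q_1q_2q_3$. For $a=b_0+\rho u\in\Sigma$, write
$u=\sum_i\lambda_iq_i$ in barycentric coordinates. The right side of~\eqref{eq:lin} equals
\[ N(a,b)=\bigl(1-\rho T_{b_1}(u)\bigr)\,\kappa_b+\sum_{i=1}^3(\rho\lambda_i)\,\kappa_b\Phi_b(q_i), \]
which is a sum of four non-negative products. We have $0.9D\le\|a-b\|\le1.1D$ and
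$0\le g_b(a)\le2\|b-b_0\|\le0.1D$. By~\eqref{eq:lin}, $N(a,b)/(2D)$ lies between $0.85\,g_b(a)$ and
$1.1\,g_b(a)$. Substituting it for $g_b(a)$ in~\eqref{eq:three} gives the required $\sigma'$, with
six terms.
\end{proof}

\paragraph{Recursion:}
Sectors are described by $O(1)$ real parameters, and conflict is a semialgebraic condition of
constant complexity on these parameters and $(b,\omega(b))$. The conflict sets therefore have
bounded VC-dimension. Let $r$ be a large constant and let $Y$ be a random sample of $B'$ of size
$O(r\log r)$. By the $\eps$-net theorem~\cite{HW87}, with probability at least $1/2$ every sector
of $Y$ has at most $|B'|/r$ conflicting points. We check this in $O(|B'|)$ time and resample until
it holds.

We assign each point of $A'$ to one sector that contains it. For each sector, we output the block
of Lemma~\ref{lem:sector} on its assigned points, and recurse on these points and the conflicting
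points of $B'$, keeping the same $D$. The depth of the recursion is at most $1+\log_rn$. From one
level to the next, the total number of points of $A$ does not grow, and the total number of points
of $B$ grows by a factor $O(\log r)$. For a sufficiently large constant $r$, the total size of the
blocks and the expected time are therefore $\Ot(n^{\eta/2}(|A'|+|B'|))$. Summing over the WSPD gives
$\Ot(n^{1+\eta/2})$, which proves Theorem~\ref{thm:euclid}.\qed

\end{document}
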